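\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bz}{\mathbf{z}}
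\newcommand{\bH}{\mathbf{H}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\ms}{\mathbf{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Lalg}{L_{\mathrm{alg}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\loc}{loc}

\begin{document}

\title[Perrin-Riou's formula in higher weight]{Perrin-Riou's formula\\ for modular forms of higher weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Perrin-Riou's conjectural formula for Kato's zeta element in terms of a Heegner cycle, for newforms on $\Gamma_0(N)$ of any weight $k\geq 4$ and at every prime $p$. The proof rests on a Gross--Zagier formula for discrete logarithms modulo an auxiliary prime. Under the main conjecture and a mild condition on the Galois image, the same formula shows that a Selmer group of dimension one is spanned by a Heegner cycle.
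\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When the $L$-function of a modular form vanishes at its centre, there are two ways to produce a class in its Selmer group. One is the Abel--Jacobi image of a Heegner cycle. The other is Kato's zeta element, which is built from Siegel units by a $p$-adic limit and has no visible connection with algebraic cycles.

A conjecture of Perrin-Riou \cite{PR}, first stated for elliptic curves, gives a formula for the second class in terms of the first. We prove this formula for forms of weight greater than two, without any hypothesis on the prime $p$.

\subsection{Kato's class}\label{sec:katoclass}
Let $f$ be a newform of weight $k=2r\geq 4$ on $\Gamma_0(N)$, with Fourier coefficients $a_n$ in a number field $L$, and let $\epsilon_f$ be the sign of its functional equation. Let $\fp$ be a prime of $L$ above $p$, and $\cO$ the ring of integers of $L_\fp$. We write $V$ for the self-dual twist of the $\fp$-adic Galois representation of $f$.

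Choose an $L$-basis $\gamma^+,\gamma^-$ of the Betti realisation of $V$, as in \S\ref{sec:setupms}. It determines periods $\Omega^\pm$ for which the modular symbols
\begin{equation}\label{eq:symbols}
[x]^\pm=\frac{(2\pi)^r}{2\,\Gamma(r)\,\Omega^\pm}\int_0^\infty \bigl(f(x+it)\pm f(-x+it)\bigr)\,t^{r-1}\,dt \qquad (x\in\Q)
\end{equation}
lie in $L$. It also determines an alternating pairing $\langle\ ,\ \rangle:V\times V\to L_\fp(1)$, by the rule $\langle\gamma^+,\gamma^-\rangle=1$.

Let $\Q_\infty$ be the cyclotomic $\Z_p$-extension of $\Q$, let $\Lambda=\cO[[X]]$ be its Iwasawa algebra, and let $\bH^1$, $\bH^2$ be the Iwasawa cohomology groups of $V$ over $\Z[1/Np]$. Fix a basis $\omega$ of $\mathrm{Fil}^0D_{\mathrm{dR}}(V)$. By \cite[Theorems 12.4 and 12.5]{Ka}, $\bH^1$ is free of rank one over $\Lambda[1/p]$ and contains a unique element $\bz=(z_i)$ such that
\[
\sum_\sigma\chi(\sigma)\exp^*(\sigma z_i)=\frac{L^{(p)}(f,\chi,r)}{\Omega^+}\,\omega
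\]
for all characters $\chi$ of the $i$-th layer of $\Q_\infty$. The superscript means that the Euler factor at $p$ is removed. \emph{Kato's class} is $z=z_0\in H^1(\Q,V)$. It lies in the Bloch--Kato Selmer group $H^1_f(\Q,V)$ when $L(f,r)=0$. For $s\in H^1_f(\Q,V)$ we write $\log_\omega(s)\in L_\fp$ for the pairing of $\omega$ with the Bloch--Kato logarithm of $\loc_p(s)$.

\subsection{The main result}\label{sec:main}
Let $K$ be an imaginary quadratic field of odd discriminant $-D<-3$ in which all primes dividing $N$ split, and let $\eta$ be its quadratic character. The Heegner cycles attached to $K$ give a class $y_K\in H^1_f(\Q,V)$, normalised in \S\ref{sec:setupheeg}. Put
\[
\Lalg(f,\eta)=\sum_{b\bmod D}\eta(b)\,[b/D]^-\in L .
\]
This is a non-zero multiple of $L(f,\eta,r)$. If $\epsilon_f=-1$, it is non-zero for a suitable $K$ by \cite{BFH}. Finally, let $\cE_p\in L^\times$ be the reciprocal of the Euler factor of $L(f,s)$ at $p$, evaluated at $s=r$. In this setting Perrin-Riou's prediction takes the following form.

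\begin{conjecture}\label{conj:PR}
Suppose that $L(f,r)=0$. If $\epsilon_f=1$, then $z=0$. If $\epsilon_f=-1$ and $L(f,\eta,r)\neq0$, then there is $c_f\in L^\times$, independent of $\fp$, such that
\[
\log_\omega(z)=c_f\cdot\cE_p\cdot\log_\omega(y_K)^2 .
\]
\end{conjecture}

Bertolini, Darmon and Venerucci \cite{BDV} proved this identity of logarithms, up to a non-zero algebraic factor, at odd primes where $f$ has finite slope and satisfies a regularity condition. Other proofs in weight two are given in \cite{BPS} and \cite{BSTW}. These arguments use $p$-adic $L$-functions and $p$-adic families, and require $p^2\nmid N$. The same restriction appears in the recent $p$-adic Gross--Zagier formula of \cite{BN}.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj:PR} holds for every $f$ and every $\fp$. More precisely, if $L(f,r)=0$, then
\[
D^{r-1}\Lalg(f,\eta)\cdot z=\pm\,\cE_p\cdot\log_\omega(y_K)\cdot y_K\qquad\text{in } H^1_f(\Q,V).
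\]
\end{theorem}

Thus $p$ may be $2$, it may divide $N$ to any power, and the residual representation may be reducible. The theorem also gives the constant up to a universal sign, and compares the classes themselves. The latter is stronger than comparing their logarithms, because $\log_\omega$ is not known to be non-zero on a non-zero Heegner class.

\begin{remark}
By Zhang's formula \cite{Zh}, the product $\Lalg(f,\eta)L'(f,r)/\Omega^+$ is an $L^\times$-multiple of the height of the Heegner cycle. This is how $L'(f,r)$ enters the original conjecture. One also expects that $z\neq0$ if and only if $L'(f,r)\neq0$. We do not prove this. It would follow from Theorem \ref{thm:main} if the height pairing were non-degenerate on Heegner cycles and the local Abel--Jacobi map were injective on them.
\end{remark}

The main step is a Gross--Zagier formula in which the complex variable is replaced by a tame character. For a finite set of primes $S$ containing those dividing $Np$, let $\cP_n(S)$ be the set of primes $\ell\notin S$ such that
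\begin{itemize}
\item $\ell\equiv1$ modulo $p^n$ and modulo each prime in $S$;
\item $-1$ and the primes in $S$ are $p^n$-th powers modulo $\ell$;
\item $a_\ell\equiv2\pmod{p^n\cO}$.
\end{itemize}
For such an $\ell$, a prime of $\Qbar$ above $\ell$ gives a Frobenius element $\Fr$ and a discrete logarithm $\psi:(\Z/\ell)^\times\to\Z/p^n$, see \S\ref{sec:notation}. For cocycles $x,x'$ with values in $V$, put
\begin{equation}\label{eq:delta}
\delta_\ell=\sum_{a\in(\Z/\ell)^\times}\psi(a)\,[a/\ell]^+,\qquad
\{x,x'\}_\ell=\bigl\langle(\Fr-1)\,x(\Fr),\,x'(\Fr)\bigr\rangle .
\end{equation}
The number $\delta_\ell$ is the first derivative of a modular element of Mazur and Tate \cite{MT}, and is often called a Kurihara number \cite{Ku}. We write $\approx$ for congruence modulo $p^{n-c}$, for all $n$ and all $\ell\in\cP_n(S)$, with $c$ independent of $n$ and $\ell$.

\begin{theorem}\label{thm:GZ}
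For all sufficiently large $S$,
\[
D^{r-1}\Lalg(f,\eta)\cdot\delta_\ell\approx\pm\{y_K,y_K\}_\ell .
\]
\end{theorem}

This formula detects $y_K$ without localising at $p$, which leads to a converse theorem. Kato's main conjecture at the prime $(X)$ of $\Lambda$ implies the inequality
\begin{equation}\label{eq:MC}
\mathrm{length}\,(\bH^1/\Lambda\bz)_{(X)}\ \leq\ \mathrm{length}\,\bH^2_{(X)} .
\end{equation}

\begin{theorem}\label{thm:converse}
Assume \eqref{eq:MC}, and that some element of $G_\Q$ acts on $V$ as a non-trivial unipotent. If $H^1_f(\Q,V)$ has dimension one, then $\epsilon_f=-1$, and $H^1_f(\Q,V)$ is spanned by $y_K$ for every $K$ with $L(f,\eta,r)\neq0$.
\end{theorem}

Both assumptions hold in each of the following cases.
\begin{itemize}
\item The prime $p\geq5$ is good and ordinary, $f$ is $p$-distinguished, and the image of $G_{\Q(\mu_{p^\infty})}$ contains a conjugate of $\SL_2(\Z_p)$. See \cite[Main Theorem II]{Ki2}, which rests on work of Skinner--Urban and Wan.
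\item The prime $p>k$ is good and non-ordinary with $a_p^2\neq4p^{k-1}$, the level $N$ is squarefree, and $a_v=-v^{r-1}$ for some prime $v\mid N$. See \cite[Theorem A]{CLW}.
\end{itemize}
Converse theorems obtained from the identity of logarithms, as in \cite{Ki2}, need the Selmer group to have non-zero localisation at $p$. Those obtained from Kolyvagin's conjecture, as in \cite{LV}, need the hypotheses of level raising. For elliptic curves, a converse at every prime has been announced in \cite{OA}.

\subsection{The case of even sign}\label{sec:even}
If $\epsilon_f=1$, then $L(f,\eta,s)$ has sign $-1$, so $\Lalg(f,\eta)=0$. The other factor on the left of Theorem \ref{thm:GZ} vanishes too. Indeed, the functional equation gives $[a/\ell]^+=\epsilon_f[a'/\ell]^+$ when $Naa'\equiv-1\pmod\ell$, and $\psi(a')=-\psi(a)$ because $\psi(-N)=0$. Hence
\begin{equation}\label{eq:even}
\epsilon_f=1\quad\Longrightarrow\quad\delta_\ell\approx0 .
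\end{equation}

\subsection{Outline of the paper}
The product $\Lalg(f,\eta)\,\delta_\ell$ is the $f$-component of an intersection number of two families of geodesics on a modular curve. In \S\ref{sec:ms} we write this number as a sum over primes $v$ of multiples of $\psi(v)$. In \S\ref{sec:heeg} we show that the coefficient of $\psi(v)$ is an intersection number of Heegner cycles in characteristic $v$. This is an elementary form of Jacquet's comparison of relative trace formulas \cite{Ja}, which was differentiated over function fields by Yun and Zhang \cite{YZ}. The sums that arise are those of Gross and Zagier \cite{GZ}.

In \S\ref{sec:frob} we study the pairing $\{\ ,\ \}_\ell$. A reciprocity law identifies the sum over $v$ with $\{y_K,y_K\}_\ell$. A second reciprocity law gives
\[
\cE_p\cdot\delta_\ell\cdot\log_\omega(s)\approx\pm\{z,s\}_\ell
\]
for every Selmer class $s$. We also show that the pairings $\{\ ,\ \}_\ell$ are jointly non-degenerate. The three theorems follow in \S\ref{sec:proof}.

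The reason that no hypothesis on $p$ is needed is that $\psi$, viewed as a Galois character, is locally trivial at every prime in $S$. Thus intersection numbers at $p$ and at the primes of bad reduction never have to be computed.

\begin{remark}
Identities between discrete logarithms obtained by differentiating in a tame character and pairing with Heegner cycles also occur in \cite{DHRV}, following Merel and Lecouturier. Kim \cite{Ki1} compares the divisibility of Kurihara numbers with that of Heegner points. Burns, Kurihara and Sano \cite{BKS} argue in the direction opposite to ours, and deduce formulas for tame derivatives for elliptic curves from Perrin-Riou's conjecture.
\end{remark}

\subsection{Notation}\label{sec:notation}
We put $w=r-1\geq1$ and $\lambda_m=a_m/m^w$. The representation $\rho$ of $G_\Q$ on $V$ is absolutely irreducible, with distinct Hodge--Tate weights. An arithmetic Frobenius at $\ell\nmid Np$ has trace $\lambda_\ell$ and determinant $\ell$. We write $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$.

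No Euler factor of $L(f,s)$ has a pole at $s=r$. By local--global compatibility, which at $p$ is \cite{Sa}, it follows that $H^i(\Q_v,V)=0$ for all $i$ when $v\neq p$, and for $i\neq1$ when $v=p$. It also follows that $H^1_e=H^1_f=H^1_g=\ker(\exp^*)$ in $H^1(\Q_p,V)$.

We regard $\Qbar$ as a subfield of $\C$, and trivialise $\Z_p(1)$ by $\zeta_{p^n}=e^{2\pi i/p^n}$. Each $\ell\in\cP_n(S)$ comes with an arbitrary prime of $\Qbar$ above it. Modulo that prime, $\psi$ is defined by
\[
a^{(\ell-1)/p^n}\equiv\zeta_{p^n}^{\psi(a)} .
\]
So $\psi(a)$ is the value at $\Fr$ of the Kummer cocycle of $a$. We extend $\psi$ to $\Q^\times$ by $\psi(\ell)=0$. It vanishes on $-1$ and on $S$. Its values are lifted arbitrarily to $\Z$ when they multiply elements of $L_\fp$ with bounded denominators.

The letter $c$ denotes constants independent of $n$, of $\ell$, and of the prime above $\ell$. An element of an $\cO/p^n$-module is $\approx0$ if it is killed by $p^c$. The signs $\pm$ in our statements depend only on $k$ and on conventions for orientations and duality.

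\section{An intersection formula for modular symbols}\label{sec:ms}

\subsection{Setup on modular symbols}\label{sec:setupms}
Let $M=4N$, let $Y=Y_1(M)$ over $\Z[1/Mp]$, and let $d$ be the degree of $Y(\C)$ over $Y_0(N)(\C)$. Let $\cL$ be the lisse $\cO$-sheaf on $Y$ whose fibre at an elliptic curve $E$ is the module of homogeneous polynomials of degree $2w$ on $T_pE$, with values in $\cO(w)$. Since $w\geq1$, it has no non-zero global section on any geometric fibre of $Y$.

A trace zero endomorphism $\alpha$ of $T_pE\otimes\Q$ defines, through the Weil pairing, the polynomial $s_\alpha(x)=\langle x,\alpha x\rangle^w$. An isogeny $\varphi$ acts by $\varphi_*s=(\deg\varphi)^w\,s\circ\varphi^{-1}$, so that $\varphi_*s_\alpha=s_{\varphi\alpha\varphi^{-1}}$. Fix a non-zero invariant symmetric form $(\ ,\ )$ on $\cL$, defined over $\Z$. The classical formula for zonal harmonics reads
\begin{equation}\label{eq:legendre}
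(s_\alpha,s_\beta)=C_w\,(\alpha^2\beta^2)^{w/2}\,P_w\!\left(\frac{\tr(\alpha\beta)}{2(\alpha^2\beta^2)^{1/2}}\right).
\end{equation}
Here $C_w\in\Q^\times$, the squares $\alpha^2$ and $\beta^2$ are scalars, and $P_w$ is the Legendre polynomial.

For $m$ prime to $Mp$, let $T_m$ be the Hecke correspondence obtained by summing $\varphi_*$ over the isogenies of degree $m$. It is self-adjoint on objects of level $\Gamma_0(N)$, and its eigenvalue on $f$ is $\lambda_m$. Put
\[
H=H^1(Y_{\Qbar},\cL(1)).
\]
We realise $V$ as the $f$-eigenspace in the part of $H[1/p]$ that comes from level $\Gamma_0(N)$. We identify $H$ with the Borel--Moore homology of $Y(\C)$ with coefficients in $\cL$.

For $x\in\Q$, let $h_x$ be the conjugate of $\mathrm{diag}(1,-1)$ by the translation by $x$. Let $\ms(x)$ be the geodesic from $x$ to $\infty$, with coefficient $s_{h_x}$. We use the same symbol for the class obtained by projecting it to $Y_0(N)$ and pulling back to $Y$. The reflection in the imaginary axis induces an involution exchanging $\ms(x)$ and $\ms(-x)$, and $\gamma^\pm$ are $L$-rational bases of its two eigenspaces on $V$. The periods in \eqref{eq:symbols} are normalised so that the $f$-component of $\ms(x)$ is
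\begin{equation}\label{eq:fcomp}
[x]^+\gamma^++[x]^-\gamma^- .
\end{equation}
In particular the numbers $[a/\ell]^\pm$ have bounded denominators at $\fp$.

The coefficient $s_{h_0}$ is a multiple of the middle monomial of degree $2w$. Since $w\geq1$, it lies rationally in the image of $1-u$ for every unipotent $u\neq1$ fixing $0$ or $\infty$. Hence $\ms(x)$ comes from a compact cycle, and the intersection pairing $\langle\ ,\ \rangle_Y$ of two such classes is defined. On $V$ we have $\langle\ ,\ \rangle_Y=C_Y\langle\ ,\ \rangle$ with $C_Y\neq0$.

\subsection{Statement of the intersection formula}\label{sec:statems}
The newform $f\otimes\eta$ has level $ND^2$, so it differs from $f$. We may therefore fix a prime $q\nmid Mp$, inert in $K$, with $\lambda_q\neq0$. Call $m$ \emph{admissible} if it is prime to $MDp$ and $\ord_q(m)=1$.

Let $\eta_u$ be the Hilbert symbol $(\,\cdot\,,-D)_u$. For positive rational numbers $n_1,n_2$, let $\Diff(n_1,n_2)$ be the set of primes $u$ with $\eta_u(-n_1n_2)=-1$. It has odd cardinality and contains no split prime. If $n_1$ and $n_2/N$ are integers, put
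\[
\rho_u(n_1,n_2)=\Bigl(\sum_{i=0}^{\ord_u n_1}\eta(u)^i\Bigr)\Bigl(\sum_{j=0}^{\ord_u(n_2/N)}\eta(u)^j\Bigr)\qquad\text{for }u\nmid D.
\]
For $u\mid D$, put $\rho_u(n_1,n_2)=2$ if $u\mid n_1$, and $\rho_u(n_1,n_2)=1$ otherwise. For an inert prime $v\nmid m$, define
\[
I_v(m)=\sum_{(n_1,n_2)}P_w\!\left(\frac{n_1-n_2}{n_1+n_2}\right)\frac{1+\ord_v(n_1n_2)}{2}\prod_{u\neq v}\rho_u(n_1,n_2),
\]
where the sum is over positive integers with $n_1+n_2=mD$, $N\mid n_2$ and $\Diff(n_1,n_2)=\{v\}$.

\begin{theorem}\label{thm:ms}
Let $m$ be admissible, and let $S$ contain the primes dividing $mMDp$. Then
\[
\Bigl\langle\sum_a\psi(a)\,\ms(a/\ell),\ T_m\sum_b\eta(b)\,\ms(b/D)\Bigr\rangle_Y\approx\pm2dC_w\sum_{\substack{v\notin S\\ v\ \mathrm{inert}}}\psi(v)\bigl(I_v(m\ell)-2I_v(m)\bigr).
\]
\end{theorem}

Here $a$ and $b$ run over representatives of $(\Z/\ell)^\times$ and $(\Z/D)^\times$. Note that $\ell\equiv1\pmod D$, so $\ell$ splits in $K$.

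\subsection{Summary of the proof}
The pairing is computed from the pairs $(\ms(a/\ell),\beta\,\ms(b/D))$ in the upper half-plane. Here $\beta$ runs, up to sign, over the integer matrices of determinant $m$ with lower left entry divisible by $N$. Such a pair is equivalent to $(\ms(0),g\,\ms(0))$, where
\[
g=\begin{pmatrix}\ell&-a\\0&1\end{pmatrix}\beta\begin{pmatrix}1&b\\0&D\end{pmatrix}=\begin{pmatrix}A&B\\C&A'\end{pmatrix}.
\]
The entries satisfy
\begin{equation}\label{eq:cong}
(A,B)\equiv-a\,(C,A')\pmod\ell,\qquad(B,A')\equiv b\,(A,C)\pmod D .
\end{equation}
Let $\cX$ be the set of integer matrices of determinant $m\ell D$ with $N\mid C$, such that no row vanishes modulo $\ell$ and no column vanishes modulo a prime factor of $D$. Each prime factor of $\ell D$ divides $m\ell D$ exactly once. It follows that $(a,b,\beta)\mapsto g$ is a bijection onto $\cX$, and that $a$ and $b$ are recovered from \eqref{eq:cong}.

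By \eqref{eq:cong}, no $g\in\cX$ is diagonal or antidiagonal, so the two geodesics are always distinct. We turn $T_m\ms(b/D)$ into a compact cycle by cutting its ends along small horocycles and adding arcs of these horocycles. The left side of Theorem \ref{thm:ms} is then $d\,(J_{\mathrm{cusp}}+J_{\mathrm{int}})$. The first term counts the intersections with the added arcs, and the second counts the crossings of the geodesics, both at level $\Gamma_0(N)$. The theorem follows from the next two propositions.

\begin{proposition}[See \S\ref{sec:cusp}]\label{prop:cusp}
We have $J_{\mathrm{cusp}}\approx0$.
\end{proposition}

\begin{proposition}[See \S\ref{sec:int}]\label{prop:int}
We have $J_{\mathrm{int}}\approx\pm2C_w\sum_v\psi(v)(I_v(m\ell)-2I_v(m))$, the sum being over the inert primes $v\notin S$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:cusp}}\label{sec:cusp}
Move a cusp to $\infty$ in such a way that its stabiliser is generated by the translation $u$ by $1$. An end of a geodesic is then a vertical line at some position $x$, with coefficient $\pm s_{h_x}$. Choose $R$ with $(1-u^{-1})R=s_{h_0}$. An end at position $0$ is closed up by the horizontal arc from $0$ to $1$ with coefficient $\pm R$, and the other ends by translates of this arc.

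An end at position $x\in(0,1)$ meets this arc with multiplicity $\pm\phi(x)$, where $\phi(x)=(s_{h_x},R)$. This is a polynomial in $x$, and \eqref{eq:legendre} gives
\[
\phi(x)-\phi(x+1)=(s_{h_x},s_{h_0})=C_w .
\]
So two ends whose positions differ by $x$ contribute $\pm C_w\overline B_1(x)$ plus a constant, where $\overline B_1$ is the periodic Bernoulli function. The sign and the constant depend only on which ends of the two geodesics are involved.

The geodesics $\ms(0)$ and $g\,\ms(0)$ share an end when an entry of $g$ vanishes. Such matrices are to be counted modulo $\pm1$ and the stabiliser of the common cusp. In the present coordinates, this stabiliser is generated by $\bigl(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\bigr)$ at $\infty$ and by $\bigl(\begin{smallmatrix}1&0\\N\ell&1\end{smallmatrix}\bigr)$ at $0$. By \eqref{eq:cong} there are four families,
\[
\begin{pmatrix}\ell d_1&j\\0&Dd_2\end{pmatrix},\quad
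\begin{pmatrix}Dd_2&0\\Nj&\ell d_1\end{pmatrix},\quad
\begin{pmatrix}j&\ell d_1\\-Dd_2&0\end{pmatrix},\quad
\begin{pmatrix}0&-Dd_2\\ \ell d_1&j\end{pmatrix},
\]
of which the last two occur only when $N=1$. In each family $d_1,d_2>0$, $d_1d_2=m$, and $j$ runs over the classes modulo $\ell Dd_2$ that are prime to $\ell D$. The difference of the positions is $\pm j/(\ell Dd_2)$. Since $\psi$ vanishes on $S$, the weight $\psi(a)\eta(b)$ is $\pm\psi(j)\eta(j)\eta(d_1)$. Both signs depend only on the family.

The constants contribute nothing, since $\eta$ has mean zero. By the distribution relation for $\overline B_1$, the remaining contribution of each family is
\[
\approx\pm C_w\sum_{d_1\mid m}\eta(d_1)\sum_{j\in(\Z/\ell D)^\times}\psi(j)\eta(j)\,\overline B_1\!\left(\frac j{\ell D}\right).
\]
The sum over $d_1$ vanishes because $q$ is inert and $\ord_q(m)=1$. \qed

\subsection{Proof of Proposition \ref{prop:int}}\label{sec:int}
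The geodesic $g\,\ms(0)$ runs from $B/A'$ to $A/C$. It crosses $\ms(0)$ exactly when $n_1=AA'$ and $n_2=-BC$ are both positive. By \eqref{eq:legendre}, the multiplicity is then
\[
\pm\,\mathrm{sign}(AC)\;C_w\,P_w\!\left(\frac{n_1-n_2}{n_1+n_2}\right).
\]
We may take $A>0$. Changing the signs of $B$ and $C$ changes the signs of $a$ and $b$, so it preserves $\mathrm{sign}(AC)\psi(a)\eta(b)$. Hence
\[
J_{\mathrm{int}}\approx\pm2C_w\sum_{\substack{n_1+n_2=m\ell D\\ N\mid n_2}}P_w\!\left(\frac{n_1-n_2}{n_1+n_2}\right)\Phi(n_1,n_2),
\]
where $\Phi(n_1,n_2)$ is the sum of $\psi(a)\eta(b)$ over the $g\in\cX$ with the given $n_1,n_2$ and with $A,C>0$.

Let $\chi=1+\varepsilon\psi$, with $\varepsilon^2=0$. Then $\Phi$ is the coefficient of $\varepsilon$ in $\sum\chi(a)\eta(b)$. A matrix in this sum is determined by the valuations of $A'$ and $C$, and we show that the sum factors accordingly.

Let $u\mid D$. If $u\nmid n_1$, all entries are units at $u$ and $\eta_u(b)=\eta_u(A'C)$. If $u\mid n_1$, then by \eqref{eq:cong} one row of $g$ is divisible by $u$ and the other consists of units. This leaves two choices of valuations, for which $\eta_u(b)$ is $\eta_u(A'C)$ and $\eta_u(AB)=\eta_u(-n_1n_2)\eta_u(A'C)$ respectively. By the product formula,
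\[
\prod_{u\mid D}\eta_u(A'C)=\prod_{u\nmid D}\eta(u)^{\ord_u(A'C)} .
\]
The prime $\ell$ is similar. If $\ell\nmid n_1$, then $\chi(a)=\chi(A/C)$. If $\ell\mid n_1$, one column is divisible by $\ell$ and the other consists of units. The two choices give $\chi(a)=\chi(A/C)$ and $\chi(a)=\chi(n_2/n_1)\chi(A/C)$.

It follows that $\sum\chi(a)\eta(b)=\prod_uO_u$, where
\[
O_u=\sum_{i=0}^{\ord_un_1}\ \sum_{j=0}^{\ord_u(n_2/N)}\eta(u)^{i+j}\chi(u)^{\ord_u(n_1)-i-j}\qquad\text{for }u\nmid\ell D .
\]
For $u\mid\ell D$ we have $O_u=1$ if $u\nmid n_1$. If $u\mid n_1$, then $O_u=1+\eta_u(-n_1n_2)$ for $u\mid D$, and $O_\ell=1+\chi(n_2/n_1)$.

Let $v\in\Diff(n_1,n_2)$. If $v\mid D$, then $v\mid n_1$, since otherwise $-n_1n_2\equiv n_1^2\pmod v$. So $O_v=0$. If $v$ is inert, then one of $\ord_vn_1$ and $\ord_vn_2$ is odd. For $v\in S$ we have $\chi(v)=1$, and again $O_v=0$. For $v\notin S$ the other valuation is zero, because $v\nmid n_1+n_2$, and in both cases the alternating sum is
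\[
O_v=\varepsilon\,\psi(v)\,\frac{1+\ord_v(n_1n_2)}2 .
\]
As $\varepsilon^2=0$, we get $\Phi(n_1,n_2)=0$ unless $\Diff(n_1,n_2)=\{v\}$ with $v\notin S$. In that case we may set $\varepsilon=0$ in the other factors, and $O_u$ becomes $\rho_u(n_1,n_2)$ for $u\neq v,\ell$.

If $\ell\nmid n_1$, then also $O_\ell=\rho_\ell(n_1,n_2)$. If $\ell\mid n_1$, the smaller of $\ord_\ell n_1$ and $\ord_\ell n_2$ is $1$, and $O_\ell$ becomes
\[
2=\rho_\ell(n_1,n_2)-2\rho_\ell(n_1/\ell,n_2/\ell).
\]
Dividing $n_1$ and $n_2$ by $\ell$ changes none of the other terms. This proves the proposition. \qed

\section{An intersection formula for Heegner cycles}\label{sec:heeg}

The calculation in this section is a variant of \cite[Chapter III]{GZ} and of its extensions to higher weight in \cite{Ne} and \cite{Zh}. We give a proof in the normalisation that we need.

\subsection{Setup on Heegner cycles}\label{sec:setupheeg}
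A \emph{cycle} is a Galois-invariant element of $\bigoplus_{x\in\Sigma}\cL_x$, for a finite Galois-stable set $\Sigma$ of CM points of $Y$. Since $Y$ is affine, there is an exact residue sequence
\begin{equation}\label{eq:gysin}
0\to H\to H^1(Y_{\Qbar}-\Sigma,\cL(1))\to\bigoplus_{x\in\Sigma}\cL_x\to0 .
\end{equation}
The coboundary of a cycle is its Abel--Jacobi class in $H^1(\Q,H)$.

Let $\fo$ be the ring of integers of $K$, and fix an ideal $\fn$ with $\fo/\fn\simeq\Z/N$. Define
\[
Z=\sum_{(E,\iota,P)}s_{\iota(\sqrt{-D})}\cdot(E,P).
\]
The sum is over the isomorphism classes of elliptic curves $E$ over $\Qbar$ with an embedding $\iota:\fo\to\End(E)$ and a point $P$ of order $M$ such that $4P$ generates $E[\iota(\fn)]$. Both actions of $\fo$ on the Lie algebra are allowed, so $Z$ is Galois-invariant. It comes from level $\Gamma_0(N)$.

We define $y_K\in H^1(\Q,V)$ to be the $f$-component of the Abel--Jacobi class of $Z$. Up to a non-zero rational factor, this is the class of the trace to $\Q$ of the usual Heegner cycle on the Kuga--Sato variety \cite[Chapter II]{Ne}. It is de Rham at $p$ by \cite{NN}, and so lies in $H^1_f(\Q,V)$.

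Let $Z'$ and $Z''$ be cycles with disjoint supports, and let $v\nmid Mp$. Take the closures of the supports over the strict henselisation of $\Z_v$. We define $(Z'\cdot Z'')_v\in\cO$ as the sum, over all pairs of branches through a common point, of their intersection multiplicity times the pairing of their coefficients.

\subsection{Statement of the intersection formula}

\begin{theorem}\label{thm:heeg}
Let $m$ be admissible.
\begin{enumerate}
\item The supports of $Z$ and $T_mZ$ are disjoint. They remain disjoint modulo every prime $v\nmid Mp$ that splits in $K$, even if $v\mid m$.
\item If $v\nmid mMp$ is inert in $K$, then $(Z\cdot T_mZ)_v=2dC_w(-D)^wI_v(m)$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:heeg}}\label{sec:proofheeg}
A common point gives an isogeny $\varphi:E_1\to E_2$ of degree $m$ between two curves with $\fo$-actions $\iota_1,\iota_2$. Consider the elements
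\[
\alpha_1=\iota_1(\sqrt{-D}),\qquad\alpha_2=\varphi^{-1}\iota_2(\sqrt{-D})\varphi
\]
of $\End(E_1)\otimes\Q$. The modules $T_qE_i$ are free of rank one over the unramified ring $\fo\otimes\Z_q$. If $\alpha_2=\pm\alpha_1$, then $\ord_q(\deg\varphi)$ would be even. Hence $\alpha_2\neq\pm\alpha_1$. In characteristic zero, and in characteristic $v$ split in $K$, we have $\End(E_1)\otimes\Q\simeq K$. So no such isogeny exists, which proves (1).

Let $v$ be as in (2). The curves are now supersingular, and $\End(E_1)\otimes\Q$ is the quaternion algebra $\mathbb B$ ramified at $v$ and $\infty$. We must count the isomorphism classes of data $(E_1,\iota_1,E_2,\iota_2,\varphi)$ over $\overline\F_v$ with $\varphi(E_1[\fn])=E_2[\fn]$. Each class gives $d$ pairs of branches on $Y$.

Define rational numbers $x,n_1,n_2$ by
\[
\tr(\alpha_1\alpha_2)=-2Dx,\qquad n_1=mD\,\frac{1+x}2,\qquad n_2=mD\,\frac{1-x}2 .
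\]
By \eqref{eq:legendre}, the coefficients of the two branches pair to $C_w(-D)^wP_w(x)$. We have $\alpha_2=x\alpha_1+j$, where $j\neq0$ anticommutes with $\alpha_1$ and $j^2=-D(1-x^2)$. So $\alpha_1$ and $\alpha_2$ generate the algebra with symbol $(-D,-n_1n_2)$. A pair with a given $x$ therefore exists in $\mathbb B$ if and only if $n_1,n_2>0$ and $\Diff(n_1,n_2)=\{v\}$. It is then unique up to conjugation, with centraliser $\Q^\times$.

Fix such a pair. All supersingular curves over $\overline\F_v$ are isogenous, so the number of classes with invariant $x$ is a product of local factors. The factor at $u\neq v$ counts the pairs of lattices $\Lambda_1\subset\Lambda_2$ in the rational Tate module, up to common scaling. Here $\Lambda_i$ must be stable under the action of $\fo$ given by $\alpha_i$, the index must be $u^{\ord_um}$, and the condition at $\fn$ must hold. We claim that this factor is $\rho_u(n_1,n_2)$ if $n_1$ and $n_2/N$ are integral at $u$, and is zero otherwise.

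Suppose that $u$ splits. In bases of eigenvectors, the inclusion has a matrix $\bigl(\begin{smallmatrix}A&B\\C&A'\end{smallmatrix}\bigr)$ with $\ord_u(AA')=\ord_un_1$ and $\ord_u(BC)=\ord_un_2$. Pairs of lattices up to scaling correspond bijectively to the choices of valuations of the four entries. The entries must be integral, and the condition at $\fn$ is $N\mid C$ for a suitable ordering of the eigenvectors. This gives the claim.

Suppose that $u$ is inert. Then $\Lambda_1$ is unique up to scaling, and $\Lambda_2=\beta^{-1}\Lambda_1$ for some $\beta$ with $\beta\alpha_2\beta^{-1}=\alpha_1$. The latter equation determines $\beta$ up to $K_u^\times$. Write $\beta=\beta_++\beta_-$, where $\beta_+$ commutes and $\beta_-$ anticommutes with $\alpha_1$. The determinants of $\beta_+$, $\beta_-$ and $\beta$ are in the ratio $n_1:n_2:mD$. The first two have even valuation, and $\beta$ preserves $\Lambda_1$ exactly when both are integral. So there is one pair if $n_1$ and $n_2$ are integral of even valuation, and there is none otherwise.

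Suppose that $u\mid D$. Then $\Lambda_1=\Lambda_2$. Each $\alpha_i$ inverts an edge of the Bruhat--Tits tree, and the lattices stable under $\alpha_i$ are given by the two ends of this edge. The element $\alpha_1\alpha_2/D$ has determinant $1$ and trace $-2x$. Computing its translation length shows that the midpoints of the two edges are at distance $\max(0,-\ord_ux)$. The edges therefore share two vertices if $\ord_un_1>0$, one if $\ord_un_1=0$, and none otherwise. This proves the claim.

At $v$, a curve in the isogeny class is specified by the valuation of the degree of a quasi-isogeny. This gives two choices up to scaling by $v$, and the choice for $E_1$ determines that for $E_2$. Both $\alpha_i$ lie in the maximal order $\cO_{\mathbb B,v}$, so $n_1$ and $n_2$ are integral at $v$ and the local factor is $2$.

Finally, the intersection multiplicity is the length of the locus to which both $\alpha_1$ and $\alpha_2$ deform. The locus for $\alpha_1$ is the canonical lifting. Modulo $v^i$, its formal group has endomorphism ring $\Z_v[\alpha_1]+v^{i-1}\cO_{\mathbb B,v}$, by \cite[Proposition 3.3]{Gr}. Since $\ord_v(j^2)=\ord_v(n_1n_2)$ is odd, the length is $(1+\ord_v(n_1n_2))/2$. Summing over $x$ gives (2). \qed

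\section{The Frobenius pairing}\label{sec:frob}

For $\ell\in\cP_n(S)$, the operator $\Fr-1$ on $V$ has trace and determinant divisible by $p^n$. So $(\Fr-1)^2\approx0$, and the adjoint of $\Fr-1$ is $\approx-(\Fr-1)$. It follows that, up to $\approx$, the pairing $\{x,x'\}_\ell$ of \eqref{eq:delta} is symmetric and depends only on the classes of $x$ and $x'$ in $H^1(G_S,V)$. In this section we prove that it is non-degenerate, and evaluate it on $y_K$ and on $z$.

\subsection{Non-degeneracy}
Let $\cG\subset G_S$ be the subgroup fixing $\mu_{p^\infty}$ and, for each $v\in S$, fixing $\mu_v$ and all $p$-power roots of $v$. Let $\cN=\cG\cap\ker\rho$. By Chebotarev's theorem, any $\sigma\in\cG$ with $\tr\rho(\sigma)\equiv2\pmod{p^n}$ is a limit of Frobenius elements of primes in $\cP_n(S)$.

\begin{lemma}\label{lem:image}
The group $\rho(\cG)$ is infinite, and has finite index in $\rho(G_\Q)\cap\SL(V)$. If $x_1,\dots,x_e\in H^1(G_S,V)$ are linearly independent, then the image of $\cN$ under $(x_1,\dots,x_e)$ is Zariski dense in $V^e$.
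\end{lemma}

\begin{proof}
The Lie algebra of $\rho(G_\Q)$ is reductive, and the trace is non-zero on it, hence on its centre. The group $G_\Q$ acts on the centre through a finite quotient. Averaging gives an invariant element of non-zero trace, which is a scalar by Schur's lemma. So there is $\sigma_0\in G_S$, fixing $\mu_v$ for all $v\in S$, which acts on $V$ by a scalar $\vartheta$ of infinite order. It acts on $\Z_p(1)$ by $\vartheta^2$.

Let $\cG'\subset G_S$ be the subgroup fixing $\mu_{p^\infty}$ and the $\mu_v$, and let $\cN'=\cG'\cap\ker\rho$. The group $\rho(\cG')$ has finite index in $\rho(G_\Q)\cap\SL(V)$. It is infinite, since otherwise an open subgroup of $G_\Q$ would act by scalars and the Hodge--Tate weights would be equal. By Kummer theory $\cG'/\cG$ embeds in a finite power of $\Z_p(1)$. So $\sigma_0$ acts on $\rho(\cG')/\rho(\cG)$ both trivially and by $\vartheta^2$, and this quotient is finite.

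The element $\sigma_0$ is central in $G_S/\cN'$, so $H^1(G_S/\cN',V)=0$ by Sah's lemma. There is no non-zero equivariant map $\cN'/\cN\to V$, because $\vartheta^2\neq\vartheta$. Hence restriction to $\cN$ is injective on $H^1(G_S,V)$. The span of the image of $\cN$ in $V^e$ is a subrepresentation. If it were proper, a non-trivial linear combination of the $x_i$ would vanish on $\cN$. The image is a $\Z_p$-module, so it is Zariski dense in its span.
\end{proof}

\begin{proposition}\label{prop:nondeg}
If $\sum_i\{x_i,x_i'\}_\ell\approx0$, then $\sum_ix_ix_i'=0$ in $\Sym^2H^1(G_S,V)$. In particular, if $\{x,x'\}_\ell\approx0$, then $x=0$ or $x'=0$.
\end{proposition}

\begin{proof}
Put $b(\sigma)=\sum_i\langle(\sigma-1)x_i(\sigma),x_i'(\sigma)\rangle$. By hypothesis and Chebotarev's theorem, $|b(\sigma)|$ is at most a constant times $|\tr\rho(\sigma)-2|$ for $\sigma\in\cG$. Choose $\sigma_1\in\cG$ with $\rho(\sigma_1)=\exp(W)$, where $W\neq0$ is small and has trace zero. For $\nu\in\cN$, take $\sigma=\sigma_1^{p^j}\nu$ and let $j\to\infty$. Then
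\[
\tr\rho(\sigma)-2=O(p^{2j}),\qquad p^{-j}(\rho(\sigma)-1)\to W,\qquad x_i(\sigma)\to x_i(\nu),\qquad x_i'(\sigma)\to x_i'(\nu).
\]
Therefore $\sum_i\langle Wx_i(\nu),x_i'(\nu)\rangle=0$ for all $\nu\in\cN$.

Choose $e\in V$ with $\langle We,e\rangle\neq0$, and let $\phi$ be any linear form on $H^1(G_S,V)$. By Lemma \ref{lem:image}, the last identity still holds when each $x(\nu)$ is replaced by $\phi(x)e$. Thus $\sum_i\phi(x_i)\phi(x_i')=0$ for all $\phi$.
\end{proof}

\subsection{The Heegner class}\label{sec:frobheeg}
By strong multiplicity one, there is an operator $t=\sum t_mT_m$, with $t_m\in\cO$ and all $m$ prime to $qMDp$, which acts on $H[1/p]$ as a non-zero scalar $t_f$ times the projector onto the $f$-isotypic part. After multiplying $t$ by a power of $p$, we may assume that $tH$ is torsion-free. Put
\[
Z_1=tZ,\qquad Z_2=T_qZ .
\]
Let $\Sigma_1$ be the set of points occurring in the cycles $T_mZ$ with $t_m\neq0$, and $\Sigma_2$ the set of points occurring in $T_qZ$. These sets are disjoint by the first paragraph of \S\ref{sec:proofheeg}. We take $S$ to contain the primes dividing $qMDp$ and these $m$. We also take it so large that the closure of $\Sigma_1\cup\Sigma_2$ is \'etale over $\Z[1/S]$.

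\begin{proposition}\label{prop:heegfrob}
We have
\[
\sum_{v\notin S\cup\{\ell\}}\psi(v)\,\bigl((T_\ell-2)Z_1\cdot Z_2\bigr)_v\approx\pm\,C_Y\,t_f\,\lambda_q\,\{y_K,y_K\}_\ell .
\]
\end{proposition}

\begin{proof}
We use the mixed extension attached to two disjoint cycles, as in \cite{Ne}.

\emph{Step 1: a principal cycle.} Lift $Z$ in the sequence \eqref{eq:gysin} and apply $t$. This gives a lift $\xi\in H^1(Y_{\Qbar}-\Sigma_1,\cL(1))$ of $Z_1$. The cocycle $x_1(\sigma)=(\sigma-1)\xi$ has values in $tH$ and represents $t_fy_K$. Since $T_\ell-\lambda_\ell$ kills $tH$, the class
\[
g=(T_\ell-\lambda_\ell)\xi\in H^1(U_{\Qbar},\cL(1))
\]
is Galois-invariant. Here $U\subset Y$ is the complement of the closure of $\Sigma_1\cup T_\ell\Sigma_1$. The residue of $g$ is $Z'=(T_\ell-\lambda_\ell)Z_1$. As $\cL$ has no geometric sections, the Hochschild--Serre spectral sequence shows that $g$ comes from a unique class in $H^1(U_\Q,\cL(1))$. For the same reason, its residue along the fibre at any $v\notin S$ is zero. So its reduction modulo each power of $p$ extends over $U_{\Z_v}$, by purity. This includes $v=\ell$.

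\emph{Step 2: reciprocity.} Restrict $g$ to $\Sigma_2$, pair it with the coefficients of $Z_2$, and take the norm to $\Q$. We obtain
\[
g(Z_2)\in H^1(\Q,\cO/p^n(1))=\Q^\times\otimes\cO/p^n .
\]
The strict local ring of $Y$ at a closed point over $v\notin S$ is factorial. Over this ring we therefore have
\begin{equation}\label{eq:kummer}
g=\sum_i(f_i)\otimes s_i ,
\end{equation}
where the $(f_i)$ are the Kummer classes of equations for the branches of $Z'$, and the $s_i$ are their coefficients. So $g(Z_2)$ has valuation $(Z'\cdot Z_2)_v$ at $v$. Since $\ell$ splits in $K$, the first paragraph of \S\ref{sec:proofheeg} shows that the closure of $\Sigma_2$ over $\Z_\ell$ lies in $U$. Thus $g(Z_2)$ is a unit at $\ell$. Moreover $(Z_1\cdot Z_2)_v=0$ for $v\notin S$. As $\psi$ vanishes on $-1$ and on $S$, the left side of the proposition equals $\psi(g(Z_2))$.

\emph{Step 3: reduction modulo $\ell$.} Let $\bar g$ be the restriction of $g$ to the fibre at $\ell$. By \eqref{eq:kummer}, its residue is the reduction of $Z'$. The Eichler--Shimura congruence says that $T_\ell$ reduces to $\Fr+\ell\langle\ell\rangle\Fr^{-1}$. This also holds on points with coefficients, by our normalisation of $\varphi_*$. The cycle $Z_1$ is invariant under $\Fr$ and under the diamond operator $\langle\ell\rangle$. Hence $\bar g$ has residue $(\ell+1-\lambda_\ell)Z_1$. In particular $\bar g$ extends to the complement of $\Sigma_1$ in $Y_{\F_\ell}$.

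The sheaf $\cL$ is tame at the cusps, and $\Sigma_1\cup\Sigma_2$ is \'etale over $\Z_\ell$. So we may identify the geometric cohomology of $Y-\Sigma_1$, absolute or relative to $\Sigma_2$, in characteristics $0$ and $\ell$. Let $Q(x)=x^2-\lambda_\ell x+\ell$. Since $Q(\Fr)$ kills $tH$, the class $Q(\Fr)\xi$ is fixed by $\Fr$. Its residue is $Q(1)Z_1$, which is the residue of $\bar g$. The difference lies in $H^{\Fr=1}$. This group is torsion, because the weights of $H[1/p]$ are $-1$ and $2w$. Thus
\begin{equation}\label{eq:gbar}
p^c\,\bar g=p^c\,Q(\Fr)\,\xi .
\end{equation}

\emph{Step 4: the mixed extension.} The relative group $H^1(Y_{\Qbar}-\Sigma_1,\Sigma_2;\cL(1))$ is an extension of $H^1(Y_{\Qbar}-\Sigma_1,\cL(1))$ by $\bigoplus_{x\in\Sigma_2}\cL_x(1)$. Push it out along the pairing with $Z_2$. This gives an exact sequence of $G_S$-modules, independent of $\ell$,
\[
0\to\cO(1)\to\cM\to H^1(Y_{\Qbar}-\Sigma_1,\cL(1))\to0 .
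\]
Its connecting map is, up to sign, evaluation at $Z_2$. Fix a lift $\tilde\xi\in\cM$ of $\xi$. By \eqref{eq:gbar} and the definition of $\psi$,
\[
\psi(g(Z_2))\approx\pm(\Fr-1)Q(\Fr)\,\tilde\xi\approx\pm(\Fr-1)^3\,\tilde\xi .
\]

Let $\cM'\subset\cM$ be the preimage of $H$. By Poincar\'e duality, $\cM'[1/p]$ is dual to the extension defining the compactly supported Abel--Jacobi class of $Z_2$. Choose a linear splitting $\cM'[1/p]=H[1/p]\oplus L_\fp(1)$. Then $\sigma$ sends $(h,0)$ to $(\sigma h,\pm\langle\sigma h,x_2(\sigma)\rangle_Y)$, where the cocycle $x_2$ represents that class. Its $f$-component is $\lambda_qy_K$.

Write $(\Fr-1)\tilde\xi=(x_1(\Fr),e)$. All terms here are bounded, because $G_S$ is compact. We have $\Fr\approx1$ on $L_\fp(1)$, and $(\Fr-1)^2\approx0$ on $tH$. Applying $\Fr-1$ twice more therefore gives
\[
(\Fr-1)^3\,\tilde\xi\approx\pm\bigl\langle(\Fr-1)x_1(\Fr),\,x_2(\Fr)\bigr\rangle_Y\approx\pm\,C_Y\,t_f\,\lambda_q\,\{y_K,y_K\}_\ell .\qedhere
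\]
\end{proof}

\subsection{Kato's Euler system}
We first record the form of Kato's results that we use. Let $\sigma_\ell\in\Lambda$ be the Frobenius element at $\ell$.

\begin{proposition}[Kato]\label{prop:kato}
There are a finite set of primes $S_0$, a stable lattice $T\subset V$, and a class $\bz'\in H^1(G_{S_0},T\otimes\Lambda)$ with the following properties. In $\bH^1$ we have $\bz'=h\bz$, with $h\in\Lambda[1/p]$ and $h\equiv1\pmod X$. Let $\ell\notin S_0$, and let $F\subset\Q(\mu_\ell)$ be a real field in which all primes of $S_0$ split completely. Then there is $\bz_F\in H^1(F,T\otimes\Lambda)$, unramified outside $S_0$, such that:
\begin{enumerate}
\item its corestriction to $\Q$ is $\mathbf P\bz'$, where $\mathbf P=1-\lambda_\ell\ell^{-1}\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2}$;
\item its image $z_F\in H^1(F,T)$ satisfies, for every character $\chi$ of $\Gal(F/\Q)$,
\[
\sum_\sigma\chi(\sigma)\exp^*(\sigma z_F)=\frac{L^{(p\ell)}(f,\chi,r)}{\Omega^+}\,\omega .
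\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be a large power of $p$, let $a\in(\Z/A)^\times$, and let $c_1,c_2\nmid6Np$ be primes. Consider the integral classes ${}_{c_1,c_2}z^{(p)}_m(f,r,k-1,a(A),\mathrm{prime}(pm))$ of \cite[(8.1.3)]{Ka}, for $m=p^i$ and $m=\ell p^i$. They satisfy the norm relations by \cite[Proposition 8.12]{Ka}. By \cite[Theorems 6.6 and 9.7]{Ka}, for even $\chi$ the $\chi$-component of their dual exponential is $h_a(\chi)L^{(pm)}(f,\chi,r)\,\omega/\Omega^+$, where
\begin{align*}
h_a(\chi)={}&c_1^2c_2^2\,\theta(a)-c_1^{2-r}c_2^2\,\bar\chi(c_1)\,\theta(ac_1)\\
&-c_1^2c_2^r\,\bar\chi(c_2)\,\theta(a/c_2)+c_1^{2-r}c_2^r\,\bar\chi(c_1c_2)\,\theta(ac_1/c_2).
\end{align*}
Here $\theta(a)\in L$ is the coordinate of Kato's modular symbol $\delta(f,k-1,a(A))$ in one of the two eigenspaces of complex conjugation, with respect to a suitable basis.

Let $\nu$ be a primitive character modulo $A$ of the corresponding parity. Then $\sum_a\nu(a)\theta(a)$ is a non-zero multiple of a non-central critical value of $L(f,\bar\nu,s)$, and so is non-zero. Choose $c_2$ with $\nu(c_2)\neq1$. Then
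\[
\sum_a\nu(a)h_a(1)=\bigl(c_1^2-c_1^{2-r}\bar\nu(c_1)\bigr)\bigl(c_2^2-c_2^r\nu(c_2)\bigr)\sum_a\nu(a)\theta(a)\neq0 .
\]
Fix $a$ with $h_a(1)\neq0$. Divide the classes by $h_a(1)$, and rescale the lattice accordingly. Let $S_0$ be the set of primes dividing $c_1c_2Np$. Then $h_a(\chi)=h_a(1)$ for all characters $\chi$ of $\Gal(F/\Q)$, which gives (2). The element $h$ is the one interpolating $h_a(\chi)/h_a(1)$ at the characters of $\Gal(\Q_\infty/\Q)$.
\end{proof}

From now on $S$ contains $S_0$. For $\ell\in\cP_n(S)$, let $F$ be the field cut out by $\psi$, and let $\Delta=\Gal(F/\Q)$. Proposition \ref{prop:kato} applies to $F$. We choose $\Fr$ to be trivial on $F$. Let $\tau$ be an element of inertia at $\ell$ that multiplies $\ell^{1/p^n}$ by $\zeta_{p^n}$. Then $\psi(\tau)=1$, as one sees from the action of inertia on the uniformiser $\zeta_\ell-1$. Put $R=\Lambda/(p^n,\sigma_\ell-1)$.

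The next lemma is Kolyvagin's derivative construction. The local argument at $\ell$ follows Rubin \cite[Chapter 4]{Ru2}.

\begin{lemma}\label{lem:derivative}
There is a cocycle $\bk:G_{S\cup\{\ell\}}\to T\otimes R$, with reduction $\kappa$ modulo $X$, such that:
\begin{enumerate}
\item $\bk(\tau)=\pm(\Fr-1)\,\bz'(\Fr)$;
\item $2\,\bk(\Fr)\in(\Fr-1)(T\otimes R)$;
\item $\loc_p\kappa$ is the reduction of $\pm\sum_{\sigma\in\Delta}\psi(\sigma)\loc(\sigma z_F)\in H^1(\Q_p,T)$, where $\loc$ is localisation at a fixed place of $F$ above $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf Q=\det(\Fr-1\mid T\otimes\Lambda)$. Modulo $p^n$, both $\mathbf P$ and $\mathbf Q$ equal $(\sigma_\ell-1)^2$ times a power of $\sigma_\ell$. So $\mathbf P\equiv\upsilon\mathbf Q\pmod{p^n}$ for some power $\upsilon$ of $\sigma_\ell$, and $\mathbf Q$ is non-zero modulo $\fp$.

It follows that $\Fr-1$ and $\Fr-\ell$ are injective on $T\otimes\Lambda$. So $H^1(\Q_\ell,T\otimes\Lambda)$ and $H^1(F\otimes\Q_\ell,T\otimes\Lambda)$ both equal $(T\otimes\Lambda)/(\Fr-1)$. This module is killed by $\mathbf Q$ and has no $p$-torsion. Restriction is the identity on it, and corestriction is multiplication by $p^n$. By the norm relation, the localisation of $\bz_F$ at $\ell$ is therefore the restriction of
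\[
\mathbf u=p^{-n}(\mathbf P-\upsilon\mathbf Q)\,\bz' .
\]

Fix a cocycle representing $\bz'$. By Shapiro's lemma, $\bz_F$ is represented by a cocycle $\mathbf c$ of $G_{S\cup\{\ell\}}$ with values in $T\otimes\Lambda[\Delta]$. After adding a coboundary, its augmentation is exactly $\mathbf P\bz'$. On the decomposition group at $\ell$ we then have
\[
\mathbf c(\sigma)=N_\Delta\mathbf u(\sigma)+(\sigma-1)x
\]
for some $x\in T\otimes\Lambda[\Delta]$, where $N_\Delta$ is the norm element. Let $x_0$ be the augmentation of $x$. Taking augmentations at $\sigma=\Fr$ gives $(\Fr-1)x_0=\upsilon\mathbf Q\,\bz'(\Fr)$. So $x_0$ is obtained from $\upsilon\bz'(\Fr)$ by applying the adjugate of $\Fr-1$. Hence $x_0=-(\Fr-1)\bz'(\Fr)$ in $T\otimes R$.

Now apply the map $\Lambda[\Delta]\to R[\varepsilon]$ given by $\sigma\mapsto1+\varepsilon\psi(\sigma)$. Since $\mathbf P=0$ in $R$, the image of $\mathbf c$ is $\varepsilon\bk$ for a cocycle $\bk$. Evaluating at $\tau$ gives (1). Evaluating at $\Fr$ gives (2), because $2N_\Delta$ maps to zero. Part (3) holds because $p$ splits completely in $F$.
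\end{proof}

The following is a tame form of Rubin's formula \cite{Ru1}. For the relation between derivative classes and $\delta_\ell$, compare \cite{KKS} and \cite{Ki2}.

\begin{proposition}\label{prop:rubin}
Suppose that $L(f,r)=0$. Then the class in Lemma \ref{lem:derivative}(3) has dual exponential $\approx\pm\cE_p\,\delta_\ell\,\omega$. For every $s\in H^1_f(\Q,V)$,
\[
\cE_p\cdot\delta_\ell\cdot\log_\omega(s)\approx\pm\{z,s\}_\ell .
\]
\end{proposition}

\begin{proof}
Let $\chi\neq1$ be a character of $\Delta$, with Gauss sum $G(\chi)$. By \eqref{eq:symbols},
\[
\frac{L(f,\chi,r)}{\Omega^+}=\frac{G(\chi)}\ell\sum_a\bar\chi(a)\,[a/\ell]^+ .
\]
We also have $\sum_a[a/\ell]^+=(\lambda_\ell-2)[0]^+=0$. Let $\zeta_F$ be the trace of $e^{2\pi i/\ell}$ to $F$, and let $\sigma_a\in\Delta$ correspond to $a$. Since $\chi(p)=1$ for all $\chi$, Proposition \ref{prop:kato}(2) says that
\[
\exp^*(z_F)=\frac{\cE_p}\ell\sum_a[a/\ell]^+\sigma_a(\zeta_F)\;\omega .
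\]
The element $\zeta_F$ is integral and has trace $-1$. Hence
\[
\sum_\sigma\psi(\sigma)\,\sigma\sigma_a(\zeta_F)\equiv\psi(a)+\sum_\sigma\psi(\sigma)\,\sigma(\zeta_F)\pmod{p^n}.
\]
The last sum does not depend on $a$, and the first assertion follows.

Scale $s$ and the pairing by fixed powers of $p$ so that they are integral. The local invariants of $\kappa\cup s$ sum to zero. They vanish outside $S\cup\{\ell,\infty\}$, where both classes are unramified. They are $\approx0$ at $\infty$ and at the primes $v\neq p$ in $S$, where the fixed class $\loc_v(s)$ is torsion. At $p$ the Tate pairing is the pairing of $\exp^*$ with $\log$, so the invariant is $\approx\pm\cE_p\delta_\ell\log_\omega(s)$. At $\ell$ the class $s$ is unramified, so the invariant is $\pm\langle\kappa(\tau),s(\Fr)\rangle$. This is $\pm\{z,s\}_\ell$ by Lemma \ref{lem:derivative}(1).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

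Let $S$ be any finite set that contains $S_0$ and is as large as required in \S\ref{sec:frobheeg}.

\subsection{Proof of Theorem \ref{thm:GZ}}
For each $m$ with $t_m\neq0$, the integers $qm$ and $qm\ell$ are admissible. Apply Theorem \ref{thm:ms} to $qm$, multiply by $t_m$, and sum over $m$. Since $\eta$ is odd, \eqref{eq:fcomp} shows that the left side becomes
\[
C_Y\,t_f\,\lambda_q\cdot\delta_\ell\cdot\Lalg(f,\eta).
\]
By Theorem \ref{thm:heeg} and the projection formula, the right side becomes
\[
\pm D^{-w}\sum_{v\notin S\cup\{\ell\}}\psi(v)\,\bigl((T_\ell-2)Z_1\cdot Z_2\bigr)_v .
\]
By Proposition \ref{prop:heegfrob}, this is $\approx\pm D^{-w}C_Yt_f\lambda_q\{y_K,y_K\}_\ell$. The constant $C_Yt_f\lambda_q$ is non-zero and independent of $n$ and $\ell$, so it may be cancelled. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $L(f,r)=0$, so that $z\in H^1_f(\Q,V)$. Taking $s=z$ in Proposition \ref{prop:rubin} and applying Proposition \ref{prop:nondeg}, we see that
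\begin{equation}\label{eq:vanish}
\delta_\ell\approx0\quad\Longrightarrow\quad z=0 .
\end{equation}
Together with \eqref{eq:even}, this shows that $z=0$ when $\epsilon_f=1$.

Next take $s=y_K$ in Proposition \ref{prop:rubin}, multiply by $D^{r-1}\Lalg(f,\eta)$, and use Theorem \ref{thm:GZ}. We obtain
\[
\bigl\{\,D^{r-1}\Lalg(f,\eta)\,z\mp\cE_p\log_\omega(y_K)\,y_K\,,\ y_K\,\bigr\}_\ell\approx0 .
\]
If $y_K\neq0$, the formula of Theorem \ref{thm:main} follows from Proposition \ref{prop:nondeg}. If $y_K=0$, Theorem \ref{thm:GZ} shows that $\Lalg(f,\eta)=0$ or $\delta_\ell\approx0$. Both sides of the formula then vanish, by \eqref{eq:vanish}.

Applying $\log_\omega$ gives Conjecture \ref{conj:PR}, with $c_f=\pm D^{1-r}\Lalg(f,\eta)^{-1}$. \qed

\subsection{Proof of Theorem \ref{thm:converse}}
By \eqref{eq:even} and Theorem \ref{thm:GZ}, it suffices to show that $\delta_\ell\approx0$ is false. We adapt the standard passage from the main conjecture to the non-vanishing of derivative classes, for which see \cite{MR} and \cite{Ki2}.

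Let $s$ span $H^1_f(\Q,V)$. Then $L(f,r)=0$ by \cite[Theorem 14.2]{Ka}. Suppose that $\delta_\ell\approx0$. By \eqref{eq:vanish} we have $z=0$. Write $\bz'=X^\mu\mathbf e$ in $\bH^1$, where $\mathbf e$ has non-zero image $e\in H^1(G_S,V)$. The integer $\mu\geq1$ is the left side of \eqref{eq:MC}.

By Poitou--Tate duality, $\bH^2/X=H^2(G_S,V)$ is dual to the space of everywhere locally trivial classes in $H^1(G_S,V)$. That space has dimension at most one. So $\bH^2_{(X)}$ is cyclic, and it has length at least $\mu$ by \eqref{eq:MC}. In particular, the map
\[
X^{\mu-1}:H^2(G_S,V)\to H^2(G_S,V\otimes\Lambda/X^\mu)
\]
is non-zero. By duality, $s$ lifts to an everywhere locally trivial class $\mathbf s$ with coefficients in the Tate dual of $V\otimes\Lambda/X^\mu$. After scaling, we may assume that $\mathbf s$ is integral and that it is locally trivial as an integral class.

By Lemma \ref{lem:image} and our hypothesis, some $\sigma_1\in\cG$ acts on $V$ as a non-trivial unipotent. For $\sigma=\sigma_1\nu$ with $\nu\in\cN$, the quantity $\langle(\sigma-1)e(\sigma),s(\sigma)\rangle$ is a polynomial in $e(\nu)$ and $s(\nu)$. Its quadratic part is $\langle(\sigma_1-1)e(\nu),s(\nu)\rangle$. By Lemma \ref{lem:image} again, we can choose $\sigma$ such that
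\begin{equation}\label{eq:choice}
\langle(\sigma-1)e(\sigma),s(\sigma)\rangle\neq0,\qquad\text{and hence}\qquad(\sigma-1)s(\sigma)\neq0 .
\end{equation}
For each $n$ choose $\ell\in\cP_n(S)$, in such a way that $\Fr\to\sigma$ as $n\to\infty$. From now on $\approx$ refers to this sequence.

We claim that the class of $\kappa$ is $\approx0$. Since $z=0$, Lemma \ref{lem:derivative}(1) gives $\kappa(\tau)\approx0$. So a bounded multiple of $\kappa$ lies in $H^1(G_S,T/p^n)$. The torsion subgroup of $H^2(G_S,T)$ is finite, so a further bounded multiple lifts to $H^1(G_S,T)$. By Proposition \ref{prop:rubin}, the dual exponential of this lift is $\approx0$. The kernel of $\exp^*$ on $H^1(G_S,V)$ is spanned by $s$. Hence $p^c\kappa=\alpha s$ in $H^1(\Q,T/p^n)$, for some $\alpha\in\cO$ depending on $n$. Lemma \ref{lem:derivative}(2) gives $\alpha\,(\Fr-1)s(\Fr)\approx0$. So $\alpha\approx0$ by \eqref{eq:choice}, which proves the claim.

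The ring $R$ maps onto $\Lambda/(p^{n'},X^{\mu+1})$ for some $n'$ with $n-n'$ bounded. By the claim, over this quotient we can write $p^c\bk=X\bk'$ in cohomology, with
\[
\bk'\in H^1\bigl(G_{S\cup\{\ell\}},\,T\otimes\Lambda/(p^{n'},X^\mu)\bigr).
\]
Take $c$ so large that $p^c\bz'=X^\mu(p^c\mathbf e)$ holds integrally. Lemma \ref{lem:derivative}(1) then gives
\[
\bk'(\tau)=\pm X^{\mu-1}(\Fr-1)\,p^ce(\Fr).
\]
The class $\bk'\cup\mathbf s$ has trivial invariant at every place other than $\ell$, and therefore also at $\ell$. This says that
\[
\bigl\langle(\Fr-1)e(\Fr),\,s(\Fr)\bigr\rangle\approx0 .
\]
Letting $n\to\infty$ contradicts \eqref{eq:choice}. \qed

\end{document}
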